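\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Commensurators of Kleinian groups:\\ infinite generation, and dimensions four and five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\def\PSL{{\rm PSL}}
\def\SO{{\rm SO}}
\def\Hn{{\bf H}^n}

\begin{document}
\maketitle

\section{Introduction}

Two subgroups of a group $G$ are {\em commensurable} when their intersection has finite index in each. The {\em commensurator} of $\Gamma<G$ is
\[ C(\Gamma)=\{g\in G: \Gamma \hbox{ and } g\Gamma g^{-1}\hbox{ are commensurable}\}. \]
Here $G=\SO(n,1)^0$ will be the group of orientation-preserving isometries of $\Hn$, $n\geq 3$, so $G=\PSL(2,{\bf C})$ when $n=3$. A {\em Kleinian group} is a discrete subgroup of $G$. It is Zariski dense exactly when its limit set lies in no proper round subsphere.

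Margulis \cite{Ma} proved that a lattice has discrete commensurator unless it is arithmetic. Greenberg and Shalom asked whether this holds for every Zariski dense Kleinian group; see \cite{BFML} for the history and consequences of the question. In dimension three the following is known.

\begin{theorem}[\cite{Gr,LLR,Mj}]\label{known}
A finitely generated Zariski dense Kleinian group in $\PSL(2,{\bf C})$ which is not a lattice has discrete commensurator.
\end{theorem}

Greenberg treated groups of the second kind. Leininger, Long and Reid treated non-free groups of the first kind without parabolics, and Mj completed the proof. The last two arguments depend on tameness and Cannon--Thurston maps. These tools are unavailable for infinitely generated groups, and also for $n\geq4$, where a finitely generated Kleinian group need not be finitely presented \cite{KP}. In those settings discreteness is known for groups of the second kind \cite{Gr,Mj}, and for infinite normal subgroups of infinite index in lattices, by Fisher, Mj and van Limbeek \cite{FML} following Koberda and Mj \cite{KM}.

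Let $P_\Gamma(s)=\sum_{\gamma\in\Gamma}e^{-s\dist(o,\gamma o)}$ be the Poincar\'e series of $\Gamma$, and $\delta$ its critical exponent. Our first theorem has no finiteness hypothesis.

\begin{theorem}\label{main}
Let $\Gamma$ be a Zariski dense Kleinian group acting on $\Hn$, $n\geq3$, which is not a lattice. If $P_\Gamma(\frac{n-1}2)=\infty$, and in particular if $\delta>\frac{n-1}2$, then $C(\Gamma)$ is discrete.
\end{theorem}

It removes finite generation from the discreteness theorem of \cite{LLR}.

\begin{corollary}\label{three}
Let $\Gamma<\PSL(2,{\bf C})$ be a Zariski dense Kleinian group which is not a lattice. If some finitely generated subgroup of $\Gamma$ is not virtually free, then $C(\Gamma)$ is discrete.
\end{corollary}

For finitely generated groups, a separate argument gives discreteness in every dimension when $P_\Gamma(2)<\infty$. The two conditions cover all cases if $n\leq5$.

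\begin{theorem}\label{five}
Let $\Gamma$ be a finitely generated Zariski dense Kleinian group acting on ${\bf H}^3$, ${\bf H}^4$ or ${\bf H}^5$. Then either $C(\Gamma)$ is discrete, or $\Gamma$ is an arithmetic lattice.
\end{theorem}

This does not settle the whole Greenberg--Shalom question. We leave open infinitely generated groups with $P_\Gamma(\frac{n-1}2)<\infty$, and finitely generated groups with $n\geq6$ and $P_\Gamma(\frac{n-1}2)<\infty=P_\Gamma(2)$. Nor do we extend the description in \cite{LLR,Mj} of when $[C(\Gamma):\Gamma]$ is infinite.

Informally, Theorem \ref{main} is proved as follows. Suppose $C(\Gamma)$ is dense. A weighted count of its elements in bounded regions of $G$ has an exponential growth rate, and sets which almost attain this rate can be made almost equidistributed at exponentially small scales (Proposition \ref{extremal}). If $\delta>\frac{n-1}2$, the conical limit set has large intersection with many of its translates. Each point of intersection produces another bounded element in the same double coset of $\Gamma$. Unless $\Gamma\backslash\Hn$ has subexponential growth, these elements exceed the maximal rate. A random walk estimate then improves subexponential growth to finite volume.

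The equidistribution step follows the method of Bourgain and Gamburd \cite{BoG}, carried to non-compact groups in \cite{dS,BIS}. Machado and Yifrach \cite{MY} also pass from expansion to finite covolume, in their work on the Stuck--Zimmer conjecture. Other borrowed ideas are credited where they appear.

\section{Limit sets and Hecke operators}

The closure of $C(\Gamma)$ has a Lie algebra normalized by $\Gamma$. So if $\Gamma$ is Zariski dense, $C(\Gamma)$ is discrete or dense. Until \S\ref{S:fg} we assume that {\bf $\Gamma$ is a Zariski dense Kleinian group and $C(\Gamma)$ is dense}. The limit set, being $C(\Gamma)$--invariant, is then the whole sphere at infinity $S$.

\subsection{}

Put $Q=n-1$ and $d=\dim G$. Fix $o\in\Hn$ with trivial stabilizer in $\Gamma$, and let $K$ be its stabilizer in $G$. Write $|g|=\dist(o,go)$, $B_R=\{g:|g|\leq R\}$ and $D(x)=\dist(x,\Gamma o)$. We give $S$ its round metric as seen from $o$, and let $\xi(t)$ be the point at distance $t$ from $o$ towards $\xi\in S$.

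Balls in $G$ refer to a left-invariant Riemannian metric, and ${\cal N}(A,r)$ is the least number of $r$--balls covering $A$. For finite $\Sigma\subset G$, the set of products of at most $L$ elements of $\Sigma$ is written $\Sigma^L$. We use $x\ll y$ for $x=O(y)$.

We need three results from the literature. The first is due to Breuillard and Gelander \cite{BrG}.

\begin{theorem}\label{free}
A dense subgroup of $G$ contains a finitely generated dense subgroup, and contains free bases of rank two free groups arbitrarily close to $1$.
\end{theorem}

The second combines Frostman's lemma with the theorem of Bishop and Jones that the uniformly conical limit set has dimension $\delta$ (\cite{BJ}, \cite[Theorem 1.2.1]{DSU}).

\begin{theorem}\label{BJ}
For $0<s<\delta$ there is a probability measure $\sigma$ on a compact set $\Lambda\subset S$ such that $r$--balls have measure $O(r^s)$, and $D(\xi(t))$ is bounded over $\xi\in\Lambda$, $t\geq0$.
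\end{theorem}

The third is de Saxc\'e's product theorem \cite{dS}, in the form \cite[Theorem 1.2]{HS}.

\begin{theorem}\label{product}
There is a neighbourhood $U_1$ of $1$ in $G$ such that for every $\kappa>0$ there is $\epsilon_1>0$ with the following property for all small $r$. Suppose $H\subset U_1$ satisfies ${\cal N}(H,r)\leq r^{\kappa-d}$ and ${\cal N}(H,t)\geq r^{\epsilon_1}t^{-\kappa}$ for all $t\geq r$, and is not contained in the $r^{\epsilon_1}$--neighbourhood of a proper closed connected subgroup. Then ${\cal N}(HHH,r)\geq r^{-\epsilon_1}{\cal N}(H,r)$.
\end{theorem}

Fix a ball $U$ about $1$ with $U\subset B_{1/20}$ and $UU\subset U_1$.

\subsection{}

Choose a finite symmetric set $F_0\subset C(\Gamma)$ which contains $1$ and generates a dense subgroup, and put $\Delta=\langle\Gamma,F_0\rangle$. Join $g\Gamma$ to $g'\Gamma$ when $g^{-1}g'\in\Gamma F_0\Gamma$. This makes $\Delta/\Gamma$ a connected vertex-transitive graph, with loops, of finite valence $q$. Let $p_k(g)$ be the probability that simple random walk goes from $\Gamma$ to $g\Gamma$ in $k$ steps, and let $\rho$ be its spectral radius.

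The function $p_k$ is symmetric and $\Gamma$--bi-invariant. The supports increase to $\Delta$, and $q^{-k}\leq p_k\leq\rho^k$ on the support. Also
\begin{equation}\label{conv}
p_{j+k}(g)=\sum_{m\in\Gamma\backslash\Delta}p_j(gm^{-1})\,p_k(m).
\end{equation}
The Hecke operator $T\varphi(x)=\sum_{g\in\Gamma\backslash\Delta}p_1(g)\varphi(gx)$ is a self-adjoint contraction of $L^2(\Gamma\backslash\Hn)$, and $T^k$ is given by $p_k$ in the same way. Orbits of commensurable groups are at finite Hausdorff distance, so there is $C_1$ with
\begin{equation}\label{lip}
|D(gx)-D(x)|\leq C_1\quad\hbox{for all $x$, whenever }p_1(g)>0.
\end{equation}

\begin{lemma}\label{sep}
There is $C_0\geq1$ such that, for $k\geq1$, a ball of radius $e^{-C_0k}$ contains at most one point of the support of $p_k$.
\end{lemma}

\begin{proof}
Choose $n+1$ small discs in $S$ such that any choice of one point from each gives a basis of null vectors in ${\bf R}^{n,1}$. Each disc contains the limit set of a rank two Schottky subgroup of $\Gamma$.

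Suppose $p_{2k}(x)>0$, so that $\Gamma\cap x^{-1}\Gamma x$ has index at most $q^{2k}$ in $\Gamma$. By the pigeonhole principle it contains an element $\gamma_i\neq1$ of word length $O(k)$ in the $i$th Schottky group. The commutator $x\gamma_ix^{-1}\gamma_i^{-1}$ lies in $\Gamma$ and is within $e^{O(k)}\dist(x,1)$ of $1$. So it is trivial if $\dist(x,1)\leq 2e^{-C_0k}$ and $C_0$ is large. Then $x$ fixes the attracting point of each $\gamma_i$, and is diagonal in a null basis. Its eigenvalues are positive and any two have product $1$. Hence $x=1$.
\end{proof}

For $0<\beta\leq1$, the growth rate mentioned in the introduction is
\[ \theta(\beta)=\sup_{\Sigma,R}\ \limsup_{k\to\infty}\Big(\sum_{g\in\Sigma^k\cap B_R}p_k(g)^\beta\Big)^{1/k}, \]
the supremum being over finite $\Sigma\subset\Delta$ and $R>0$. A coset of $\Gamma$ meets $B_R$ in boundedly many points, so $\theta(\beta)\leq q$.

\begin{lemma}\label{start}
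We have $\rho<1$, and $\theta(\beta)>1$ for some $\beta\in(0,1)$.
\end{lemma}

\begin{proof}
If $\rho=1$, the automorphism group of the graph is amenable \cite{SW}, so $\Delta$ has almost invariant vectors in $\ell^2(\Delta/\Gamma)$. A free pair in $\Delta$ close to $1$ almost fixes a unit vector of $L^2(G)$, and hence one of $L^2(G\times\Delta/\Gamma)$. As $\Gamma$ is discrete, the latter is a multiple of the regular representation of $\Delta$. This contradicts non-amenability of the free group.

Next choose a finite $F\subset\Delta$ containing $1$ such that, whenever $|g|\geq1$, some $f\in F$ has $|gf|\leq|g|-\frac12$. Take a free pair in $\Delta\cap B_\epsilon$. Each of its $2^m$ positive words of length $m$ is moved into $B_1$ by an element of $F^{\lceil2\epsilon m\rceil}$. For small $\epsilon$ and large $m$ we obtain at least $2^{m/2}$ distinct elements. They lie in $\Sigma^{Cm}$ and in the support of $p_{Cm}$, for fixed $\Sigma$ and $C$. Thus $\theta(\beta)\geq2^{1/(2C)}q^{-\beta}$.
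\end{proof}

\section{Extremal sets}

\subsection{Products in linear groups.}

The next lemma allows us to multiply sets without losing cardinality. It adapts the general position argument of Abels, Margulis and Soifer \cite{AMS} and Quint's generic product \cite{Qu}. Valuations are used much as in \cite{GHW}.

\begin{lemma}\label{align}
Let $\Delta'<G$ be finitely generated and dense, and let $\tau>0$. There are a finite set $F\subset\Delta'\cap U$, a constant $C$, and a set of pairs in $\Delta'\times\Delta'$, called {\em aligned}, such that:
\begin{enumerate}
\item for all $a,b\in\Delta'$, the pair $(a,fb)$ is aligned for all but at most $\tau|F|$ elements $f\in F$;
\item for $R\geq2$, multiplication is at most $R^C$--to--one on aligned pairs of elements of word length at most $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Change basis over ${\bf Q}(i)$ so that $\Delta'$ lies in the split group ${\bf G}=\SO_{n+1}$, with diagonal maximal torus ${\bf T}$ and triangular maximal unipotent subgroups ${\bf N}^\pm$. Let ${\cal R}$ be the ring generated by $i$ and the entries of $\Delta'$, and ${\bf k}$ its fraction field. By Noether normalization, ${\cal R}$ is integral over a polynomial ring ${\bf Z}[1/N][t_1,\ldots,t_m]$.

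By a {\em place} we mean an extension to ${\bf k}$ of one of these absolute values on ${\bf Q}(t_1,\ldots,t_m)$: the degree norm; the Gauss norm at a prime dividing $N$; or evaluation at a point $\omega\in{\bf R}^m$ with algebraically independent coordinates. There are finitely many non-archimedean places, and boundedly many places above each $\omega$.

Over the completion at a place $v$ there is a Cartan decomposition ${\bf G}({\bf k}_v)={\cal K}{\bf T}^+{\cal K}$; see \cite{BT} for the non-archimedean case. Here ${\cal K}$ is a bounded subgroup, and ${\bf T}^+$ is the part of the torus where all positive roots have absolute value at least $1$. Below, ``bounded'' means in terms of $v$ and $F$ only. Call $(a,b)$ {\em aligned at $v$} if
\begin{equation}\label{al}
a=g_1\alpha g_2,\qquad b=g_2^{-1}\alpha' g_3,\qquad\alpha,\alpha'\in{\bf T}^+,
\end{equation}
with the $g_i$ bounded by the constant produced in the next two paragraphs.

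Let $\psi$ be a regular function with $\psi(1)=1$ whose non-vanishing set is the big cell ${\bf N}^-{\bf T}{\bf N}^+$. Its two-sided translates span a space of some finite dimension $s$. Since $\Delta'\cap U$ is Zariski dense, it contains arbitrarily large finite sets $F$ such that a function in this space is determined by its values at any $s$ points of $F$. For $k,k'\in{\cal K}$, the function $f\mapsto\psi(kfk')$ takes the value $1$ on ${\cal K}$. So it is bounded away from zero at all but fewer than $s$ points of $F$.

Write $a=k_1\alpha k$ and $b=k'\alpha'k_2$. For each of the remaining $f$ we have $kfk'=u^-tu^+$ with bounded factors. Then $(a,fb)$ satisfies (\ref{al}) with
\[ g_1=k_1\alpha u^-t\alpha^{-1},\qquad g_2=(u^-t)^{-1}k,\qquad g_3=\alpha'^{-1}u^+\alpha'k_2, \]
all of which are bounded.

\medskip\noindent{\bf Claim:} {\em Suppose $(a,b)$ and $(\bar a,\bar b)$ are aligned at $v$ and $ab=\bar a\bar b$. Suppose that corresponding entries of their diagonal factors have absolute values within a factor $2$. Then $a^{-1}\bar a$ is bounded at $v$.}

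\medskip\noindent{\bf Proof of Claim:} Put $x=g_1^{-1}\bar g_1$ and $\chi=\alpha\alpha'$. Both $x$ and $\chi^{-1}x\chi$ are bounded, and we must bound $\alpha^{-1}x\alpha$. The Weyl translates of the big cell cover ${\bf G}$. By the Nullstellensatz, $x=wu^-tu^+$ with bounded factors and $w$ one of a fixed set of Weyl representatives.

As $\chi^{-1}u^+\chi$ is bounded, so is the triangular matrix $(w^{-1}\chi^{-1}w\chi)(\chi^{-1}u^-\chi)$. Hence so are its diagonal and unipotent factors. Conjugating the unipotent factor by $\alpha'$ shows that $\alpha^{-1}u^-\alpha$ is bounded. The diagonal factor is the product of $w^{-1}\alpha^{-1}w\alpha$ and $w^{-1}\alpha'^{-1}w\alpha'$. The logarithms of the absolute values of these two lie in the pointed cone spanned by the positive coroots, so each is bounded. Since $\alpha^{-1}u^+\alpha$ is bounded too, the Claim follows.

\medskip
Consider the elements of ${\cal R}$ obeying the bounds of the Claim at all non-archimedean places. The coefficients of their characteristic polynomials are polynomials in the $t_i$ with bounded degree and denominators. Choose a finite set $\Omega$ of points $\omega$, any half of which determines a polynomial of that degree. Then only finitely many of these elements are also bounded at all places above at least half of $\Omega$.

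Call a pair {\em aligned} if it is aligned at all non-archimedean places, and at all places above at least half of $\Omega$. The number of exceptions in (1) is bounded independently of $F$ and $\Omega$, so (1) holds once $F$ is large. For (2), record the places at which a pair is aligned and the dyadic sizes of the entries of $\alpha,\alpha'$ there. There are $R^{O(1)}$ possible records. Given the product and the record, the Claim leaves boundedly many choices for $a$.
\end{proof}

\subsection{Flattening.}

Fix a finite set $F_1\subset\Delta\cap U$ which contains $1$ and, for some $c>0$, lies in the $c$--neighbourhood of no proper closed connected subgroup. A fine net in $U$ will do, since otherwise a limit of Lie algebras would be a non-zero proper ideal.

\begin{lemma}\label{flat}
For every $\kappa>0$ there is $\epsilon_0>0$ such that the following holds for small $r$. Let $\mu$ be a probability measure on $U$, and $\mu'$ its left translate by an element of $U$. Suppose $t$--balls have $\mu$--mass at most $r^{-\epsilon_0}t^\kappa$ for $t\geq r$, and $r$--balls have mass at most $r^\alpha$, where $0\leq\alpha\leq d-2\kappa$. Then there are $f_1\in F_1$ and a set ${\cal G}$ of pairs with $(\mu\times\mu')({\cal G})\geq1/(10|F_1|)$, such that the image of $(\mu\times\mu')|_{\cal G}$ under $(a,b)\mapsto af_1b$ gives every $r$--ball mass at most $r^{\alpha+\epsilon_0}$.
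\end{lemma}

\begin{proof}
Take $\epsilon_0=\min(\kappa,\epsilon_1)/20$ and $J=r^{-2\epsilon_0}$, and write ${\cal N}(A)={\cal N}(A,r)$. Let $P$ be the set of centres of $2r$--balls with mass more than $r^{\alpha+\epsilon_0}$ for the law of $af_1b$, for some $f_1\in F_1$. Then ${\cal N}(P)\ll r^{-\alpha-\epsilon_0}$. If $aF_1b\not\subset P$ with probability at least $1/10$, we are done by choosing the most frequent $f_1$.

Otherwise the set $A$ of $a\in U$ with $\mu'\{b:aF_1b\subset P\}\geq2/3$ has $\mu(A)\geq1/2$. Put $A_1=AF_1$. For $x,x'\in A_1$ we have $xx'^{-1}=(xb)(x'b)^{-1}$, with $xb,x'b\in P$ for a set of $b$ of measure at least $1/3$. That set has covering number $\gg r^{-\alpha}$. Hence
\begin{equation}\label{small}
{\cal N}(A_1A_1^{-1})\ll{\cal N}(P)^2r^\alpha\ll Jr^{-\alpha}.
\end{equation}

We now follow Tao \cite{Ta}. With $C$ large and $c$ small, let $H$ be the set of $h\in UU$ for which $\{x\in A_1:\dist(xh,A_1)\leq Cr\}$ has covering number at least $cr^{-\alpha}/J$. Note that $F_1\subset H$. Fix $a_0\in A$. Given $h_1,h_2,h_3\in H$ and $x_i,x_i'\in A_1$ with $\dist(x_ih_i,x_i')\leq Cr$, the element $a_0h_1h_2h_3a_0^{-1}$ is within $O(r)$ of
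\[ (a_0x_1^{-1})(x_1'x_2^{-1})(x_2'x_3^{-1})(x_3'a_0^{-1}). \]
For fixed $h_i$, the four factors determine the $x_i$ up to $O(r)$. So (\ref{small}) gives
\[ {\cal N}(HHH)\ll(Jr^{-\alpha})^4(Jr^\alpha)^3=J^7r^{-\alpha}. \]

Let $a,a'$ be independent with law $\mu$ conditioned on $A$, and let $\lambda$ be the law of $a^{-1}a'$. Up to a constant, $\lambda$ satisfies the same bounds on balls as $\mu$. By (\ref{small}) and Cauchy--Schwarz, two independent copies of $aa'^{-1}$ are $2r$--close with probability $\gg r^\alpha/J$. On rearranging, two independent copies of $a^{-1}a'$ are $Cr$--close with probability $\gg r^\alpha/J$. So the set of $h$ whose $Cr$--ball has $\lambda$--mass $\gg r^\alpha/J$ has $\lambda$--mass $\gg1/J$. For such $h$ we have $\mu\{a\in A:\dist(ah,A)\leq Cr\}\gg1/J$, whence $h\in H$. Thus $\lambda(H)\gg1/J$, and
\[ {\cal N}(H)\gg r^{-\alpha}/J,\qquad{\cal N}(H,t)\gg r^{3\epsilon_0}t^{-\kappa}\quad(t\geq r). \]
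So $H$ satisfies the hypotheses of Theorem \ref{product}, while ${\cal N}(HHH)\ll r^{-16\epsilon_0}{\cal N}(H)$. This is a contradiction.
\end{proof}

\begin{proposition}\label{extremal}
Suppose $\theta=\theta(\beta)>\rho^\beta$. For every $\eta>0$ there is $b>0$ with the following property. For every $a>0$ there is a finite $\Sigma\subset\Delta$, and for all large $L$ there are a set $A_L\subset\Sigma^L\cap U$ and an integer $k_L\in[L,bL]$, such that:
\begin{enumerate}
\item $|A_L|\,(\min_{A_L}p_{k_L})^\beta\geq\theta^{k_L}e^{-aL}$;
\item every $e^{-L}$--ball contains at most $e^{-(d-\eta)L}|A_L|$ points of $A_L$.
\end{enumerate}
\end{proposition}

It will matter that $b$ does not depend on $a$.

\begin{proof}
Put $h=\frac12\log(\theta/\rho^\beta)$ and let $0<\epsilon<h$. Call $|A|(\min_Ap_k)^\beta$ the {\em value} of $(A,k)$. In the definition of $\theta$, sort the terms by the dyadic size of $p_k$ and translate into $U$. This gives pairs $(A,k)$ with $k$ arbitrarily large, $A\subset U$, and value at least $(\theta e^{-\epsilon/2})^k$. The elements of $A$ have word length $O(k)$ in a fixed finitely generated group $\Delta'<\Delta$, which we take to contain $F_0\cup F_1$.

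We describe how to {\em double} such a pair. Apply Lemma \ref{align} with $\tau=1/(20|F_1|^2)$. For some $f\in F$, all but a proportion $1/(20|F_1|)$ of the pairs $(x,y)\in A\times A$ have $(xf_1,fy)$ aligned for every $f_1\in F_1$. Suppose we are given $f_1\in F_1$ and a set ${\cal G}\subset A\times A$ of proportion at least $1/(10|F_1|)$. Discard its non-aligned pairs. For a fixed proportion of the rest, $f_2xf_1fy\in U$ for a single $f_2$ from a fixed finite subset of $\Delta'$. Let $A^+$ be the set of these products, and $k^+=2k+C$ for a suitable constant $C$. By Lemma \ref{align}(2) and (\ref{conv}):
\begin{itemize}
\item the value of $(A^+,k^+)$ is at least $k^{-O(1)}$ times the square of the value of $(A,k)$;
\item uniform measure on $A^+$ is at most $k^{O(1)}$ times the image of uniform measure on $A\times A$ restricted to ${\cal G}$.
\end{itemize}
In particular, for each radius, the largest mass of a ball grows by a factor at most $k^{O(1)}$. Word lengths at most double, up to an additive constant.

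First double repeatedly with $f_1=1$ and ${\cal G}=A\times A$, obtaining pairs $(A^i,k^i)$. If $k^0$ is large enough, all of them have value at least $(\theta e^{-\epsilon})^{k^i}$, because $\sum2^{-i}\log k^i=O(\log k^0)$. As $p_k\leq\rho^k$, it follows that $|A^i|\geq e^{hk^i}$. By Lemma \ref{sep}, a ball of radius $e^{-C_0k^j}$ contains a proportion at most $e^{-hk^j}$ of $A^j$. Hence it contains a proportion at most $e^{O(i^2)-hk^j}$ of $A^i$ for $i>j$. Stop when $L\leq k^i\leq3L$. Then $t$--balls have mass at most $e^{o(L)}t^\kappa$ for $t\geq e^{-L}$, where $\kappa=\min(h/(3C_0),\eta/2)$.

Now continue doubling, with $f_1$ and ${\cal G}$ supplied by Lemma \ref{flat} for $r=e^{-L}$. For large $L$ each step raises $\alpha$ by at least $\epsilon_0/2$. So after at most $\lceil2d/\epsilon_0\rceil$ steps we have (2). This number does not depend on $\epsilon$, and so gives a bound $k_L\leq bL$ with $b$ independent of $\epsilon$. The value is at least $(\theta e^{-\epsilon})^{k_L}L^{-O(1)}$, which gives (1) if $\epsilon<a/b$.
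\end{proof}

\subsection{Smoothing.}

\begin{lemma}\label{smooth}
Let $\varphi_1,\varphi_2,\varphi_3$ be probability densities on $B_1$, bounded by $M\geq1$. Left or right translation by $g$ changes $\varphi_1*\varphi_2$ by $O(M^2\dist(g,1)^{1/2})$ in $L^2$. Left translation changes $\varphi_1*\varphi_2*\varphi_3$ by $O(M^3\dist(g,1)^{1/2})$ in $L^\infty$.
\end{lemma}

\begin{proof}
Let $\pi$ be the left regular representation, let $v,w$ be unit vectors, and suppose first that $g\in K$. The Lie algebra of $K$ is spanned by copies of $\mathfrak{so}(3)$. So on an $m$--dimensional representation of $K$, the operator $g-1$ has norm $\ll\min(1,m\dist(g,1))$. Schur orthogonality gives
\[ \int_K|\langle(\pi(g)-1)\pi(k)v,w\rangle|^2\,dk\ll\sup_m\frac{\min(1,m\dist(g,1))^2}m\leq\dist(g,1). \]
Since $\varphi_1$ is at most $M$ times the indicator of a compact left $K$--invariant set, $\|(\pi(g)-1)\pi(\varphi_1)\|\ll M\dist(g,1)^{1/2}$.

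The same holds for $g$ in any fixed conjugate of $K$. Finitely many conjugates have Lie algebras spanning that of $G$, so by telescoping it holds for all $g\in G$. Apply the operator to $\varphi_2$. Inversion gives the statement about right translation, and Cauchy--Schwarz gives the last statement.
\end{proof}

\begin{proposition}\label{cover}
Suppose that $A_L\subset\Sigma^L\cap U$ and $k_L\leq bL$ satisfy Proposition \ref{extremal}(2) with $\eta=1/100$, and that $|A_L|\min_{A_L}p_{k_L}\geq e^{-aL}$, where $a>0$. Then there are a finite $\Sigma'\subset\Delta$ and, for large $L$, integers $j_L\leq7bL$, such that every $e^{-L}$--ball $B$ centred in $B_2$ satisfies
\[ \sum_{g\in B\cap\Sigma'^L}p_{j_L}(g)\geq e^{-(d+7a)L}. \]
\end{proposition}

\begin{proof}
We prove a lower bound $c_Le^{-dL}$ by passing from $L/2$ to $L$. For $L$ in an initial bounded interval, density of $\Delta$ gives some such bound.

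Take the weighted set at level $L/2$ and add boundedly many left translates of it. This gives a measure $\nu\ll p_{j_{L/2}+O(1)}$ on a fixed bounded set, with mass at least $c_{L/2}e^{-dL/2}$ on each $e^{-L/2}$--ball centred in $B_3$. Let $\mu$ be uniform on $A_{L'}$, where $L'-L$ is a large constant. Let $\varphi\ll e^{L/100}$ be the density obtained by spreading each of its atoms over an $e^{-L'}$--ball.

By Lemma \ref{smooth}, the probability density $\varphi^{*3}$ varies by $o(1)$ over distances $O(e^{-L/2})$. Therefore $\nu*\varphi^{*3}\gg c_{L/2}$ on a neighbourhood of $B_2$, and so $\nu*\mu^{*3}(B)\gg c_{L/2}e^{-dL}$.

On the other hand $\mu\leq e^{aL'}p_{k_{L'}}$, and a coset of $\Gamma$ meets a bounded set in boundedly many points. So (\ref{conv}) gives $\nu*\mu^{*3}\ll e^{3aL}p_{j_L}$, with $j_L=j_{L/2}+3k_{L'}+O(1)$. Thus $c_L\gg e^{-3aL}c_{L/2}$. Iterating, we get $c_L\geq e^{-6aL-O(\log L)}$ and $j_L\leq6bL+O(\log L)$, and all word lengths are $O(L)$.
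\end{proof}

Take $\beta$ from Lemma \ref{start}. The sets of Proposition \ref{extremal} satisfy these hypotheses with $a=b\log q$. Forgetting the weights, we obtain:

\begin{corollary}\label{steer}
There is a finite $\Sigma_0\subset\Delta$ such that, for large $L$, every point of $B_2$ is within $e^{-L}$ of $\Sigma_0^L$.
\end{corollary}

\section{Proof of Theorem \ref{main}}

We assume $P_\Gamma(Q/2)=\infty$ and show that $\Gamma$ is a lattice. There are two cases, according as $\delta<Q$ or $\delta=Q$, and both rest on one inequality.

\subsection{A counting inequality.}

Let $\ell$ run through an unbounded set of positive numbers, and let $E_\ell\subset S$ be non-empty and $e^{-\ell}$--separated. Say that these sets have {\em multiplicity $M_\ell$} if for each $R$, uniformly in $\ell$ and $x\in\Hn$,
\[ \#\{\gamma\in\Gamma:\dist(\gamma x,\zeta(\ell))\leq R\hbox{ for some }\zeta\in E_\ell\}\ll M_\ell. \]

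\begin{proposition}\label{key}
Suppose that $\delta>Q/2$, and that either $|E_\ell|\gg e^{Q\ell}$ or $\delta=Q$. Then $|E_\ell|/M_\ell\leq e^{2(Q-\delta)\ell+o(\ell)}$.
\end{proposition}

\begin{proof}
Write $E=E_\ell$ and $M=M_\ell$. Fix $\beta$ from Lemma \ref{start}, put $\theta=\theta(\beta)$, and fix a small $\eta>0$. Choose $s\in(Q/2,\delta)$ with $\delta-s<\eta/2$, and take $\sigma$ and $\Lambda$ from Theorem \ref{BJ}.

If $|E|\gg e^{Q\ell}$, put ${\cal H}=\{1\}$. Otherwise $\delta=Q$. In that case take a maximal $e^{-\eta\ell}$--separated subset of $K$, and use Corollary \ref{steer} to move each point by at most $e^{-\eta\ell}$ into $\Sigma_0^{\eta\ell}$; let ${\cal H}$ be the resulting list. Let $\lambda$ be the law of $h^{-1}\zeta$, for uniform $h\in{\cal H}$ and $\zeta\in E$. For $t\geq e^{-\ell}$, a $t$--ball has $\lambda$--mass $O(t^Q)$ in the first case and $O(t^{\eta Q})$ in the second. In both cases the exponent exceeds $2(Q-s)$.

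The following is a second moment argument in the manner of Marstrand and Mattila \cite{Mat}.

\medskip\noindent{\bf Claim 1:} {\em There is $W\subset B_1\times B_1$, of Haar measure $\gg1$, such that for $(g_1,g_2)\in W$,}
\[ \lambda\{\zeta:g_1^{-1}\zeta\hbox{ and }g_2\zeta\hbox{ are within }e^{-\ell}\hbox{ of }\Lambda\}\gg e^{-2(Q-s)\ell}. \]

\noindent{\bf Proof of Claim 1:} Let $\sigma_\ell(\xi)$ be $e^{Q\ell}$ times the $\sigma$--mass of the $e^{-\ell}$--ball about $\xi$, so that $\sigma_\ell\ll e^{(Q-s)\ell}$. Put
\[ I(g_1,g_2)=\int\sigma_\ell(g_1^{-1}\zeta)\,\sigma_\ell(g_2\zeta)\,d\lambda(\zeta). \]
If $g$ is uniform in $B_1$, then so is $g^{-1}$, and $g\zeta$ is uniform in $S$. Hence ${\bf E}I\gg1$.

If $\zeta,\zeta'$ are at distance $t>0$, then $(g\zeta,g\zeta')$ is a pair at distance $O(t)$ whose law has density $O(t^{-Q})$. For $t$ bounded below, this holds because $g\mapsto(g\zeta,g\zeta')$ is a submersion. For small $t$, note that the law is $K$--invariant, and that $g$ multiplies the chordal distance by $\exp(-\frac12(b_\zeta+b_{\zeta'})(g^{-1}o))$. Here $b_\zeta$ is the Busemann function vanishing at $o$. The gradient of $b_\zeta+b_{\zeta'}$ is bounded below on the unit ball about $o$, so this factor has bounded density, as required.

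It follows that ${\bf E}\,\sigma_\ell(g\zeta)\sigma_\ell(g\zeta')\ll\max(t,e^{-\ell})^{s-Q}$. Therefore
\[ {\bf E}I^2\ll\iint\max(\dist(\zeta,\zeta'),e^{-\ell})^{-2(Q-s)}\,d\lambda\,d\lambda\ll1. \]
By the Paley--Zygmund inequality, $I\gg1$ on a set of measure $\gg1$. The upper bound on $\sigma_\ell$ now gives the Claim.

\medskip
Take $A=A_\ell$ and $k=k_\ell$ from Proposition \ref{extremal} with $a=\eta$, and put $w=\min_Ap_k$. In what follows, the constants in $O(\eta\ell)$ do not depend on $\eta$, and $\ell$ is large in terms of $\eta$.

\medskip\noindent{\bf Claim 2:} {\em There are integers $j=2k+O(\eta\ell)$ and $N\gg|E|e^{-2(Q-s)\ell}$, and a set $Y\subset\Delta$ with $|Y|\geq|A|^4e^{-o(\ell)}$, such that each $y\in Y$ factors as $u_2u_1$ where:
\begin{enumerate}
\item the $u_i$ are bounded in $G$ and have word length $O(\ell)$ in a fixed finite set;
\item $p_j(u_i)\geq w_*$, where $w_*=w^2e^{-O(\eta\ell)}$;
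\item for $N$ points $\zeta\in E$, both $u_1^{-1}\zeta$ and $u_2\zeta$ are within $O(e^{-\ell})$ of $\Lambda$.
\end{enumerate}}

\noindent{\bf Proof of Claim 2:} Let $c>0$ be a lower bound, independent of $\ell$, for the proportion of $B_2\times B_2$ occupied by $W$. Apply Lemma \ref{align} with $\tau=c/12$ to a finitely generated dense subgroup of $\Delta$ containing all the $A_\ell$. For independent uniform $a_1,\ldots,a_4\in A$, put
\[ x_1=f'a_2fa_1,\qquad x_2=a_4fa_3. \]
We can fix $f,f'\in F$ so that $(a_2,fa_1)$, $(a_4,fa_3)$ and $(x_2,x_1)$ are all aligned with probability at least $1-c/4$.

Spread each $a_i$ over an $e^{-\ell}$--ball, obtaining densities $O(e^{\eta\ell})$, and call the resulting products $\tilde x_1,\tilde x_2$. Averaging over $B_2\times B_2$, we find $h_1,h_2$ such that $(\tilde x_1h_1,h_2\tilde x_2)\in W$ with probability at least $c$. Move $h_1,h_2$ by at most $e^{-5\eta\ell}$ into $\Sigma_0^{5\eta\ell}$. By Lemma \ref{smooth} the probability changes by $O(e^{2\eta\ell-5\eta\ell/2})$, so it stays above $c/2$.

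Hence a proportion $c/4$ of the quadruples satisfy the three alignments and have $(x_1h_1,h_2x_2)$ within $O(e^{-\ell})$ of $W$. Let $Y$ be the set of their products $h_2x_2x_1h_1$. It has the required size by Lemma \ref{align}(2). For each $y\in Y$ fix one such quadruple. By Claim 1, some $h\in{\cal H}$ makes (3) true for $u_1=hx_1h_1$ and $u_2=h_2x_2h^{-1}$. Part (1) is clear. Part (2) follows from (\ref{conv}), since the factors other than the $a_i$ account for $O(\eta\ell)$ steps of the walk. This proves Claim 2.

\medskip
Consider the $N|Y|$ pairs $(y,\zeta)$ so obtained. The points $u_1^{-1}(\zeta(\ell))$ and $u_2(\zeta(\ell))$ are each within bounded distance of some $\xi(\ell)$ with $\xi\in\Lambda$. So they are within bounded distance of orbit points $\gamma_1o$ and $\gamma_2o$ respectively. Following the ray to $\xi$ shows that each $\gamma_i$ has word length $O(\ell)$ in a fixed finite subset of $\Gamma$. Set
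\[ m=u_1\gamma_1,\qquad z=\gamma_2^{-1}y\gamma_1=\gamma_2^{-1}u_2m. \]
Then $mo$ is within bounded distance of $\zeta(\ell)$, the element $z$ is bounded in $G$, and $p_{2j}(z)=p_{2j}(y)$.

Let $\nu(z)$ be the number of pairs producing $z$. Only $O(M)$ of them produce a given coset $\Gamma m$. Indeed, there are $O(M)$ choices of $m$ in the coset, by the definition of multiplicity. Once $m$ is known there are $O(1)$ choices for each of $\zeta$, the bounded element $u_1\in m\Gamma$, and the bounded element $u_2\in\Gamma zm^{-1}$. So (\ref{conv}) gives
\[ p_{2j}(z)\gg w_*^2\,\nu(z)/M. \]

Thus either there are many distinct $z$, or their weights, and hence those of the $y$, are large. To combine the two possibilities, use $\nu^{-1}+N^{-1}\geq\nu^{-\beta}N^{\beta-1}$:
\[ \sum_zp_{2j}(z)^\beta+\sum_{y\in Y}p_{2j}(y)^\beta
=\sum_{(y,\zeta)}p_{2j}(z)^\beta\Big(\frac1{\nu(z)}+\frac1N\Big)
\gg|Y|\Big(\frac{w_*^2N}M\Big)^\beta. \]
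By Proposition \ref{extremal}(1), the right side is at least $\theta^{4k}e^{-O(\eta\ell)}(N/M)^\beta$. Since $j$ is comparable to $\ell$, the definition of $\theta$ bounds the left side by $\theta^{2j}e^{o(\ell)}=\theta^{4k}e^{O(\eta\ell)}$. Hence $N/M\leq e^{O(\eta\ell)}$. As $\eta$ was arbitrary, the proposition follows.
\end{proof}

\subsection{The case $\delta<Q$.}

We show that this case cannot occur. Let $\phi(x)$ be the total mass at $x$ of a Patterson--Sullivan density for $\Gamma$. It is a positive $\Gamma$--invariant eigenfunction of the Laplacian with eigenvalue $\lambda_0=\delta(Q-\delta)>0$. So the spectrum of $\Gamma\backslash\Hn$ lies in $[\lambda_0,\infty)$; see \cite{Su2}.

If $\delta=Q/2$, then $\Gamma$ and its finite index subgroups are of divergence type. Each has a unique $\delta$--conformal density up to scale \cite{Su1,Ro}. So every element of $C(\Gamma)$, and by density every element of $G$, multiplies $\phi$ by a constant. As $G$ is perfect, $\phi$ is constant, contradicting $\lambda_0>0$.

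Now let $Q/2<\delta<Q$, so that we may choose $h$ with
\[ 2(Q-\delta)<h<4\lambda_0/Q. \]
We use a variant of Ledrappier's inequality between entropy and the bottom of the spectrum \cite{Le}. Let $u_0$ be the Green potential on $\Hn$ of a smooth radial bump function of integral one about $o$. Its integral over the sphere of radius $t$ tends to $1/Q$. The sum $u=\sum_\gamma u_0\circ\gamma$ is the potential of the projected bump. It belongs to $W^{1,2}(\Gamma\backslash\Hn)$ because $\lambda_0>0$. For small $a>0$, testing its equation against $\log^+(u/a)$ gives
\[ 4\lambda_0\int(\sqrt u-\sqrt a)_+^2\leq\int_{u>a}\frac{|\nabla u|^2}u\leq\log\frac1a+O(1). \]
Take $a=e^{-h\ell}/\ell$ and unfold the integral to $\Hn$:
\begin{equation}\label{green}
\int_{\{x\in\Hn:\,u(x)>e^{-h\ell}\}}u_0\leq\frac{h\ell}{4\lambda_0}+o(\ell).
\end{equation}

If the measure of $S_t=\{\xi:u(\xi(t))\leq e^{-ht}\}$ tended to zero, the left side of (\ref{green}) would be at least $\ell/Q-o(\ell)$, contrary to the choice of $h$. So $S_\ell$ has measure $\gg1$ for an unbounded set of $\ell$. Let $E_\ell$ be a maximal $e^{-\ell}$--separated subset of it; then $|E_\ell|\gg e^{Q\ell}$.

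For $\zeta\in E_\ell$, each $\gamma$ with $\dist(\gamma(\zeta(\ell)),o)\leq\ell+2R$ contributes $\gg e^{-Q\ell}$ to $u(\zeta(\ell))$. So these sets have multiplicity $e^{(Q-h)\ell}$. Proposition \ref{key} gives $h\leq2(Q-\delta)$, a contradiction.

\subsection{The case $\delta=Q$.}

Let $V_\ell$ be the volume of the shell $\{\ell-1<D\leq\ell\}$ in $\Gamma\backslash\Hn$.

\medskip\noindent{\bf Claim 3:} {\em $V_\ell\leq e^{o(\ell)}$, and $\theta(1)\geq1$.}

\medskip\noindent{\bf Proof of Claim 3:} Let ${\cal F}$ be the Dirichlet domain centred at $o$. As $\zeta$ runs through a maximal $e^{-\ell}$--separated subset of $S$, the balls of radius $2$ about $\zeta(\ell)$ cover the part of ${\cal F}$ lying over the shell. Suppose $V_\ell\geq1$, and sort these balls dyadically by the volume in which they meet ${\cal F}$. We get $v>0$ and a set $E_\ell$ with $|E_\ell|v\gg V_\ell/\ell$, each of whose balls meets ${\cal F}$ in volume at least $v$. The translates of ${\cal F}$ are disjoint, so $E_\ell$ has multiplicity $1/v$. Proposition \ref{key} gives $V_\ell\leq e^{o(\ell)}$.

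Consequently $e^{-\epsilon D}\in L^2$ for all $\epsilon>0$, and $Te^{-\epsilon D}\geq e^{-\epsilon C_1}e^{-\epsilon D}$ by (\ref{lip}). Truncating, for any $\epsilon>0$ we find a non-zero function $0\leq\psi\leq1$, supported in a compact set $\Omega$, with $\langle T\psi,\psi\rangle\geq(1-\epsilon)\|\psi\|^2$. For even $k$, Jensen's inequality gives
\[ \langle(1_\Omega T1_\Omega)^k\psi,\psi\rangle\geq(1-\epsilon)^k\|\psi\|^2. \]
Let $\tilde\Omega\subset\Hn$ be a compact set mapping onto $\Omega$, and $\Sigma$ the finite set of $g$ with $p_1(g)>0$ and $g\tilde\Omega\cap\tilde\Omega\neq\emptyset$. Lifting paths to $\tilde\Omega$ shows that the left side is $\ll\sum_{g\in\Sigma^k\cap B_R}p_k(g)$ for a fixed $R$. So $\theta(1)\geq1-\epsilon$, which proves the Claim.

\medskip
Since $\rho<1$, Proposition \ref{extremal} now applies with $\beta=1$ and $\eta=1/100$. So Proposition \ref{cover} holds with a fixed $b$ and arbitrarily small $a$. Put $k=j_\ell\leq7b\ell$, and take $\Lambda$ from Theorem \ref{BJ} with $s$ close to $Q$.

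Let $x=\xi(t)$ with $t\leq\ell$. The set of $g\in B_1$ with $g\xi$ within $e^{-\ell}$ of $\Lambda$ has measure $\gg e^{(s-Q)\ell}$. So it contains the centres of $\gg e^{(d+s-Q)\ell}$ disjoint $e^{-\ell}$--balls. For $g$ in these balls $D(gx)\leq R$, with $R$ independent of $x$ and $\ell$. If $\varphi$ is the indicator of $\{D\leq R\}$, Proposition \ref{cover} therefore gives
\[ T^k\varphi\gg e^{-(Q-s+7a)\ell}\quad\hbox{on }\{D\leq\ell\}. \]

Let $\chi$ be the indicator of the shell. By (\ref{lip}), for large $\ell$ we have $\langle T^i\varphi,\chi\rangle=0$ for all $i<i_0=\ell/(2C_1)$. For any self-adjoint contraction, this implies the Carne--Varopoulos bound \cite{Ca}
\[ \langle T^k\varphi,\chi\rangle\leq2e^{-i_0^2/(2k)}\|\varphi\|\,\|\chi\|. \]
Comparing the two estimates,
\[ V_\ell^{1/2}\ll\exp\Big(\Big(Q-s+7a-\frac1{56\,bC_1^2}\Big)\ell\Big). \]
For $a$ small and $s$ near $Q$ this decays exponentially. So $\Gamma\backslash\Hn$ has finite volume, and Theorem \ref{main} is proved.\qed

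\section{Finitely generated groups}\label{S:fg}

We now drop the standing assumption on $C(\Gamma)$.

\begin{proposition}\label{fg}
If $\Gamma$ is a finitely generated Zariski dense Kleinian group with $P_\Gamma(2)<\infty$, then $C(\Gamma)$ is discrete.
\end{proposition}

The link used below between minimal affine subspaces and von Neumann dimension is in the spirit of \cite{BPV,Be}.

\begin{proof}
Suppose $C(\Gamma)$ is dense. Recall that $G$ acts by affine isometries, without a fixed point, on a Hilbert space which receives a smooth equivariant harmonic map $\iota$ from $\Hn$. One may take the Sobolev space $H^{Q/2}(S)$ modulo constants, with its M\"obius invariant norm, and $\iota(x)=(\xi\mapsto b_\xi(x))$; see \cite{VGG}.

For any such map, $\|\iota(x)-\iota(y)\|^2=f(\dist(x,y))$ has constant Laplacian in $y$. So $f'(t)$ is a multiple of $(\sinh t)^{-Q}\int_0^t\sinh^Q$. Hence $f'=O(1)$ and $f''=O(e^{-t})$. Differentiating once in each variable gives
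\begin{equation}\label{decay}
|\langle d\iota(v),d\iota(v')\rangle|\ll e^{-\dist(x,y)}
\end{equation}
for unit tangent vectors $v$ at $x$ and $v'$ at $y$.

Restrict to the closed affine span of $\iota(\Hn)$. By (\ref{decay}), its linear part is spanned by vectors whose matrix coefficients are square summable on $\Gamma$. So it embeds in a multiple of $\ell^2(\Gamma)$. Let $\gamma_1,\ldots,\gamma_m$ generate $\Gamma$. As $\Gamma$ is non-amenable, the quadratic function $\sum_i\|\gamma_iz-z\|^2$ has a unique minimizer $z_0$. Projection to a closed invariant affine subspace does not increase this function, so every such subspace contains $z_0$. Thus the closed affine span ${\cal A}(\Gamma)$ of $\Gamma z_0$ is the smallest one. Its linear part is generated by the vectors $\gamma_iz_0-z_0$, and so has von Neumann dimension at most $m$.

If $\Gamma'$ is normal of finite index in $\Gamma$, then ${\cal A}(\Gamma')$ is $\Gamma$--invariant, and therefore equals ${\cal A}(\Gamma)$. It follows that ${\cal A}(\Gamma)$ is invariant under $C(\Gamma)$, and hence under $G$. Replace $\iota$ by its projection to ${\cal A}(\Gamma)$. This is again equivariant, harmonic and non-constant, so (\ref{decay}) holds for it. Normalize so that $\|d\iota(v)\|=1$ for unit $v$.

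Take unit vectors $v_1,\ldots,v_J$ at points $x_1,\ldots,x_J$. The Gram matrix of the $d\iota(v_i)$ over the von Neumann algebra of $\Gamma$ is positive and square integrable. It has trace $J$ and rank at most $m$. By Cauchy--Schwarz and (\ref{decay}),
\[ J^2\leq m\sum_{i,j,\gamma}|\langle d\iota(v_i),d\iota(\gamma v_j)\rangle|^2\ll\sum_{i,j,\gamma}\cosh^{-2}\dist(x_i,\gamma x_j). \]
Choose the $x_i$ independently and uniformly on the sphere of radius $t$ about $o$, take expectations, and let $J\to\infty$. We get $1\ll\sum_\gamma I_t(\gamma)$, uniformly in $t$, where $I_t(\gamma)$ is the mean of $\cosh^{-2}\dist(x,\gamma y)$ over $x,y$ in that sphere.

For $Q\geq2$, the function $\cosh^{-2}\dist$ is superharmonic in each variable, so $I_t(\gamma)\leq\cosh^{-2}|\gamma|$. This bound is summable, and $I_t(\gamma)\to0$ for each $\gamma$ as $t\to\infty$. Dominated convergence gives a contradiction.
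\end{proof}

\begin{proof}[Proof of Theorem \ref{five}]
Suppose $C(\Gamma)$ is not discrete. Then $P_\Gamma(2)=\infty$ by Proposition \ref{fg}. Since $(n-1)/2\leq2$, Theorem \ref{main} shows that $\Gamma$ is a lattice. It is arithmetic by \cite{Ma}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{three}]
If $C(\Gamma)$ is not discrete, then $P_\Gamma(1)<\infty$ by Theorem \ref{main}. By Selberg's lemma, it suffices to show that every finitely generated torsion-free $\Gamma_0<\Gamma$ is then free. If $\Gamma_0$ is elementary it is cyclic, since the Poincar\'e series of a rank two parabolic group diverges at $1$.

Otherwise draw its Cayley graph on $\Gamma_0o$ in the ball model, with straight edges. The edges at $\gamma o$ have Euclidean length $O(e^{-|\gamma|})$, so the total length is finite. Hence almost every Euclidean plane separating two given limit points meets only finitely many edges, and $\Gamma_0$ has more than one end. By Stallings' theorem it is a non-trivial free product. Grushko's theorem and induction on rank show that it is free.
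\end{proof}

\end{document}
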